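# Null dust limits and weak cosmic censorship for biaxial Bianchi IX vacuum spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take the Einstein vacuum equations in $4+1$ dimensions in biaxial Bianchi IX symmetry, with smooth data of finite mass and arbitrary size on a complete outgoing light cone. We prove that the data whose development has an incomplete future null infinity form a nowhere dense set in the scale-critical $H^2$ topology. This is weak cosmic censorship in a vacuum setting where black holes form from regular data.

The main step is to show that a naked singularity must produce unbounded blue-shift. Otherwise its rescalings converge to solutions of the Einstein–null dust system without incoming radiation, and rigidity of these limits gives a contradiction. Once the blue-shift is large, a small vacuum pulse collapses like a shell of null dust and traps a sphere.

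## 1. Introduction

This paper applies the relation between weak limits of vacuum spacetimes and null dust, established by Luk and Rodnianski [LR], to the weak cosmic censorship conjecture. There are three results.

1. A **breakdown criterion**: in the absence of trapped or marginally trapped spheres, a solution stays smooth while the blue-shift of ingoing rays stays bounded.
2. A **collapse theorem**: a large blue-shift turns an arbitrarily small incoming pulse into a black hole.
3. A **stability theorem** at critical regularity, which makes this collapse an open condition.

### 1.1. The problem

**Conjecture 1.1** (Weak cosmic censorship [Pen, C99b]). *The maximal development of generic asymptotically flat vacuum data has a complete future null infinity.*

Christodoulou [C99a] proved the analogous statement for the spherically symmetric Einstein–scalar field system, for data of bounded variation. In vacuum, spherical symmetry leaves no dynamics. Bizoń, Chmaj and Schmidt [BCS] observed that in $4+1$ dimensions one may keep only the $U(2)$ symmetry of a Berger sphere. This *biaxial Bianchi IX* class contains gravitational waves and black holes. Their numerics also indicate naked singularities at the threshold of collapse.

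**Problem 1.2.** *Prove Conjecture 1.1 in the biaxial Bianchi IX class.*

### 1.2. Main results

The precise statements are in Section 4.

**Theorem 1.3.** *Among smooth biaxial vacuum data of finite mass, those with an incomplete future null infinity are nowhere dense in the $H^2$ topology. Each of them lies on the boundary of an open set of data that form trapped spheres and have a complete future null infinity.*

**Theorem 1.4.** *If a first singularity forms at the centre and no sphere in its past is trapped or marginally trapped, then the blue-shift of the ingoing rays in its past is unbounded.*

Like the norm in [C99a], the $H^2$ norm is at the scaling-critical level. It is the weakest Sobolev norm for which the question has content: trapped spheres form from data arbitrarily close to Minkowski in $H^s$ for $s<2$, whereas Cauchy stability holds in $H^2$. We do not prove genericity in the $C^\infty$ topology, and we say nothing about data without symmetry.

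### 1.3. Related works

*Cosmic censorship in symmetry.* Christodoulou's theorem rests on [C93], and genericity is necessary by [C94]. An and Tan [AT] treated the charged scalar field, and Cicortas [Cic] the circularly symmetric scalar field in $2+1$ dimensions. To our knowledge there is no earlier theorem of this kind for an asymptotically flat vacuum class in which black holes form.

*The Bianchi IX class.* The closest earlier result is due to Dafermos and Holzegel [DH], building on [Daf]. They proved that null infinity is complete once a trapped or marginally trapped sphere is present. Holzegel [Hol] proved asymptotic stability of the Schwarzschild solution. Singularities at the centre are not covered by these works.

*Blue-shift instability.* The idea that blue-shift destabilizes naked singularities is Christodoulou's [C99a]. It was developed in [LL, An], and Li [Li] placed the perturbation inside the past cone of the singularity, as we do. Vacuum naked singularities of limited regularity in $3+1$ dimensions were constructed in [RS].

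*Rigidity arguments.* Excluding blow-up through a Liouville theorem for non-radiating solutions follows the pattern of [DKM]. That such solutions should be stationary is familiar from [C87, AS]. We also use estimates by scaling [Sim], a doubling argument [PQS] and a ghost weight [Ali].

### 1.4. Brief discussion of the proof

We use two ideas from [LR]. First, $L^2$ bounds on the shear give compactness, and the only possible defect in the limit is a transported null dust. Second, a short pulse in the sense of [C09] behaves like a shell of such dust.

**Example 1.5** (A blue-shifted shell). A pulse of width $\delta$ and amplitude $a\delta^{3/2}$ has $H^2$ norm comparable to $a$. After a blue-shift by the factor $\kappa^{-1}$, its width is $\kappa\delta$ and its Schwarzschild radius is of order $a\delta\kappa^{-1/2}$. If $a\kappa^{-3/2}$ is large, the pulse is still a thin shell when it reaches that radius.

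This example is why Theorem 1.4 implies Theorem 1.3. To prove Theorem 1.4, suppose that the blue-shift is bounded. This is exactly a scale-invariant $L^2$ bound for the shear on ingoing cones, so rescalings converge. Because the data are smooth, the limits have no incoming radiation. Two scenarios must then be excluded.

1. *Self-similar collapse.* Cones over Poincaré–Einstein metrics [FG, Ped] are nontrivial self-similar solutions with a regular centre and finite blue-shift. We show that a self-similar limit without incoming radiation is a cone over a Taub–NUT–AdS metric with zero mass parameter. Such a cone has infinite blue-shift unless it is flat.
2. *Concentration at a smaller scale.* Here we extract an eternal limit of constant positive mass. It carries neither dust nor outgoing radiation, and is therefore static. It must then be Schwarzschild, which has trapped spheres.

### 1.5. Outline of the paper

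**Sections 2 and 3** set up the equations and the initial value problem, and **Section 4** states the theorems. **Section 5** constructs the limits and **Section 6** excludes the first scenario. **Section 7** proves an estimate for regions of small mass, and **Section 8** excludes the second scenario. Collapse and stability are proved in **Sections 9 and 10**. **Appendix A** treats higher regularity.

## 2. Geometric preliminaries

### 2.1. Double null coordinates

Let $\sigma_i$ be left-invariant forms on $\mathbb S^3$ such that $\frac14\sum\sigma_i^2$ is the unit round metric. We study
$$g=-\Omega^2\,du\,dv+\frac{r^2}4\left(e^{2B}(\sigma_1^2+\sigma_2^2)+e^{-4B}\sigma_3^2\right),\tag{2.1}$$
where $\Omega,r,B$ depend on $(u,v)$ and $\partial_ur<0$. Put
$$S(B)=\tfrac13(4e^{-2B}-e^{-8B}),\qquad W=1-S.$$
Then $W=8B^2+O(B^3)$, and $W>0$ and $BW'>0$ for $B\ne0$. Define
$$\lambda=\partial_vr,\quad k=-\frac{\Omega^2}{2\partial_ur},\quad \omega=\partial_v\log\Omega^2,\quad f=\frac{2\lambda}k,\quad \mathfrak m=1-f,\quad \mu=r^2\mathfrak m .$$
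Thus $f=|\nabla r|^2$, and $\mu$ is twice the Hawking mass. A sphere is *trapped* if $\lambda<0$.

We mostly use $(v,r)$ as coordinates, and call $\{v=\mathrm{const}\}$ a *cone*. We write $\partial_r$ for the derivative along cones, $D$ for $\partial_v$ at fixed $u$, and $T=D-\lambda\partial_r$ for $\partial_v$ at fixed $r$. Then
$$\partial_rD=(D+\partial_r\lambda)\partial_r,\qquad D\log|\partial_ur|=\partial_r\lambda .$$
Finally, set $y=r\partial_rB$, $\Theta=r^{3/2}DB$, $\psi=r^{3/2}B$ and $\chi=D\psi$.

### 2.2. Null structure equations

In these variables the vacuum equations [BCS, DH] read
$$\partial_r\log k=2y^2/r,\tag{2.2}$$
$$\partial_r(r^2\lambda)=krS,\tag{2.3}$$
$$\partial_r\Theta=-r^{-1/2}\left(\tfrac32\lambda y+\tfrac14kS'\right),\tag{2.4}$$
$$\partial_r\omega=-r^{-1}(6y\,DB+3\partial_r\lambda),\tag{2.5}$$
$$D\lambda=\omega\lambda-2r(DB)^2 .\tag{2.6}$$
They imply $\partial_r\lambda=k(\mathfrak m-W)/r$, as well as
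$$Dk=k(\omega-\partial_r\lambda),\qquad rDy=-(kS-\tfrac32\lambda)y-\tfrac32rDB-\tfrac14kS',\tag{2.7}$$
$$\partial_r\mu=2r(fy^2+W),\qquad D\mu=4\Theta^2/k+2r\lambda W,\tag{2.8}$$
$$\partial_r\chi=(D+\partial_r\lambda)\partial_r\psi=P\psi,\qquad P=\frac k{r^2}\left(\frac32S-\frac98f+\frac{W'(B)}{4B}\right).\tag{2.9}$$

### 2.3. Scaling

Given $v_0$, $\rho>0$ and $b$, the *rescaling*
$$r\mapsto r/\rho,\quad v\mapsto e^{-2b}(v-v_0)/\rho,\quad B\mapsto B-b,\quad k\mapsto k,\quad\lambda\mapsto e^{2b}\lambda$$
preserves (2.2)–(2.7), with $S$ replaced by
$$S_\gamma=\tfrac13(4e^{-2B}-\gamma e^{-8B}),\qquad \gamma=e^{-6b}.$$
For every $\gamma\ge0$ these are the vacuum equations for (2.1), with $\sigma_1^2+\sigma_2^2=d\theta^2+\sin^2\theta\,d\varphi^2$ and with $\sigma_3$ replaced by $d\vartheta+\sqrt\gamma\cos\theta\,d\varphi$.

## 3. Existence theorems

### 3.1. The characteristic initial value problem

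Fix any smooth vacuum metric (2.1) on $\{0\le u\le v\le2\}$, with a regular axis $\{u=v\}$ and with $r=v/2$ on $\{u=0\}$. At a regular axis the metric is smooth on $\mathbb R\times\mathbb R^4$, so that $B=O(r^2)$ and $\mu=O(r^6)$.

**Definition 3.1.** The space $\mathcal X$ consists of the smooth functions $B_0:[0,\infty)\to\mathbb R$ that agree with the data of this solution on $[0,1]$, and for which the solution of
$$\frac{d\mu}{dr}=2r(r^2-\mu)(B_0')^2+2rW(B_0),\qquad\mu(0)=0,$$
satisfies $\mu<r^2$ for $r>0$ and $M:=\sup\mu<\infty$.

The fixed solution only expresses regularity at the vertex. After scaling, every smooth complete expanding light cone of finite mass belongs to such a space. On $\{u=0\}$ we keep $r=v/2$, so that $\lambda=\frac12$, $k=1/f$ and $\omega=r(B_0')^2$ there.

The quotient $\mathcal Q$ of the maximal development is a past set in $\{0\le u\le v\}$, and $\partial_ur<0$ on it by the Raychaudhuri equation (2.2). Define
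$$v_*=\sup\{v:(v,v)\in\mathcal Q\},\qquad \kappa(v)=k|_{r=0}\quad(v<v_*).$$
Every point of $\mathcal Q$ has $u<v_*$. Proper time on the axis is $\kappa\,dv$, so $\kappa^{-1}$ is the **blue-shift**.

Following [C99b], future null infinity $\mathcal I^+$ is *complete* if the affine length in $J^-(\mathcal I^+)$ of the ingoing ray $\{v=\mathrm{const}\}$ tends to infinity with $v$. The affine parameter is normalized by $|dr/ds|=1$ on $\{u=0\}$.

### 3.2. Extension and completeness

The next two lemmas are essentially those of [Daf, DH].

**Lemma 3.2.** *Consider a smooth solution on a compact characteristic rectangle away from the axis, with its future corner removed. It extends smoothly to the corner if either (1) $r^{\pm1},k^{\pm1},B,\lambda,DB$ are bounded, or (2) $\lambda\ge0$.*

*Proof.* In case (1), $\log|\partial_ur|$ and $y$ are bounded by their equations along $D$. Equations (2.3)–(2.5) form a semilinear wave system for $(r,B,\log\Omega^2)$, whose first derivatives are then bounded. Such a solution extends.

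In case (2), monotonicity bounds $r^{\pm1}$, and (2.2) bounds $k$ from above. Since $\mu\le r^2$, (2.8) bounds $\mu$ and $\int(DB)^2dv$, hence $\lambda$ and $B$. Now (2.7), (2.2) and (2.4) bound $y$, $k^{-1}$ and $DB$ in turn. ∎

**Lemma 3.3.** *If $v_*=\infty$, or if $\lambda\le0$ somewhere, then $\mathcal I^+$ is complete.*

*Proof.* Integrating (2.8) inwards gives $\mu\le M$ and $\lambda>0$ on $\{r^2>M\}$. On $\{r^2\ge2M\}$ we have $f\ge\frac12$, and $k\approx1$ by (2.2) and (2.8). The affine parameter on a cone is proportional to $\int k\,dr$. It therefore suffices to show that every cone with $v$ large reaches $r^2=2M$ inside a strip $\{u\le u_1\}$ that lies entirely in $\mathcal Q$.

This is clear if $v_*=\infty$. Otherwise, let $u_1$ be the infimum of $u$ over $\{\lambda\le0\}$. By Lemma 3.2(2), $\mathcal Q$ contains the strip $\{u\le u_1\}$. Suppose the ray $u=u_1$ reached $r^2>M$. Then $\lambda>0$ up to that point by (2.6). So $\lambda>0$ on the whole of this ray and of its neighbours, contradicting the choice of $u_1$. Thus $r^2\le M$ on $u=u_1$. ∎

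## 4. Main results

Give $\mathcal X$ the topology of $H^2_{\rm loc}([1,\infty))$. Let $\mathcal E\subset\mathcal X$ be the set of data with incomplete $\mathcal I^+$. Let $\mathcal T$ be the interior of the set of data whose development contains a trapped sphere.

**Theorem 4.1** (Weak cosmic censorship). *The sets $\mathcal E$ and $\mathcal T$ are disjoint. For every $B_0\in\mathcal E$ there are smooth functions $h_n$, supported in a fixed compact interval, with $\|h_n\|_{H^2}\to0$ and $B_0+h_n\in\mathcal T$. In particular, $\mathcal E$ is nowhere dense in $H^2_{\rm loc}$, and in any weighted $H^2$ topology.*

**Theorem 4.2** (Breakdown criterion). *If $v_*<\infty$ and $\lambda>0$ on $\{v<v_*\}$, then $\inf_{v<v_*}\kappa(v)=0$.*

**Theorem 4.3** (Collapse). *Fix $G\in C_c^\infty((0,1))$ with $\int(G')^2=1$. There is $A_0=A_0(G)$ with the following property. Let $B_0\in\mathcal X$ and $2\le v_0<v_*$, with $\lambda>0$ on $\{v\le v_0\}$, and suppose that*
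$$A:=a\left(\frac{v_0}{2\kappa(v_0)}\right)^{3/2}\ge A_0 .$$
*Then for all small $\delta>0$ the function $B_0+a\delta^{3/2}G((2r-v_0)/\delta)$ belongs to $\mathcal X$, and its development has a trapped sphere $(u_1,v_1)$ with $u_1<v_0<v_1$.*

**Theorem 4.4** (Stability). *Let $\bar B_0\in\mathcal X$ and $2\le v_0<\bar v_*$, with $\bar\lambda>0$ on $\{v\le v_0\}$. Let $B_0^n\to\bar B_0$ in $\mathcal X$. Then $v_*^n>v_0$ for large $n$, and $(B,k,f)$ converge uniformly on $\{v\le v_0\}$. If the development of $\bar B_0$ has a trapped sphere $(u_1,v_1)$ with $u_1<v_0<v_1$, then $\bar B_0\in\mathcal T$.*

*Proof of Theorem 4.1, assuming the other three.* Lemma 3.3 gives disjointness. It also shows that $B_0\in\mathcal E$ has $v_*<\infty$ and $\lambda>0$. Given $a>0$, Theorem 4.2 provides a $v_0$ for which Theorem 4.3 applies. The perturbation has $H^2$ norm $O(a)$.

The perturbed solution is unchanged on $\{v\le v_0\}$, so it has $v_*>v_0$ by Theorem 4.2. Theorem 4.4 places its data in $\mathcal T$. Hence $\mathcal E$ lies in the boundary of an open set. ∎

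## 5. General compactness results

**In Sections 5, 6 and 8 we assume, for contradiction, that $v_*<\infty$, that $\lambda>0$ on $\{v<v_*\}$, and that $\inf\kappa>0$.** We work in $\{1\le v<v_*\}$, and constants may depend on the solution. By (2.8), $0<f\le1$.

### 5.1. A priori estimates

**Proposition 5.1.** *Let $E=e^{-2B}$. On every cone,*
$$k\approx1,\qquad\int y^2\frac{dr}r\lesssim1,\qquad|B(v,r')-B(v,r)|\lesssim|\log(r'/r)|^{1/2},\tag{5.1}$$
$$E\lesssim1,\qquad\lambda\lesssim E,\qquad|D^jB|+|D^{j-1}\omega|\lesssim_j(E/r)^j\quad(j\ge1).\tag{5.2}$$

*Proof.* *Step 1: Estimates from the axis.* Equation (2.2) and Cauchy–Schwarz give (5.1). If $B(v,r)$ were very negative, then $S$ would be very negative on $[r/2,r]$. Since $S\le1$ everywhere, (2.3) would give $\lambda<0$. So $E\lesssim1$, and $S$ and its derivatives are $O(E)$.

By (5.1), $E$ varies along cones more slowly than any power of $r$. Hence, for $\sigma>0$,
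$$\int_0^r s^{\sigma}E^j(1+|y|)\frac{ds}s\lesssim r^\sigma E^j,\qquad \int_r^{v/2}s^{-\sigma}E^j(1+|y|)\frac{ds}s\lesssim r^{-\sigma}E^j .\tag{5.3}$$
Integrating (2.3) and (2.4) from the axis gives $\lambda+r|DB|\lesssim E$.

*Step 2: Estimates from the data.* Assign the weights $0,1,1,i,i$ to
$$k,\quad\lambda,\quad S^{(l)}(B),\quad r^iD^iB,\quad r^iD^{i-1}\omega .$$
By (2.6) and (2.7), $rD$ raises the weight of a polynomial in these quantities by one. Also $rDy$ is affine in $y$, with coefficients of weight one. Commuting (2.4) and (2.5), we find that
$$r^{j+1/2}\partial_rD^j\Theta\qquad\text{and}\qquad r^{j+2}\partial_rD^j\omega$$
are affine in $y$, with coefficients of weight $j+1$.

The first involves only $D^iB$ with $i\le j$ and $D^i\omega$ with $i<j$. The second involves $D^{j+1}B$ as well. We integrate inwards from the smooth data, using (5.3). This estimates $\omega,D\Theta,D\omega,D^2\Theta,\dots$ in that order. ∎

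In particular $|D\Theta|\lesssim E^2r^{-1/2}$. In a limit this says that there is no incoming radiation.

### 5.2. Existence of limits

**Proposition 5.2.** *Rescale with parameters $(v_n,\rho_n,b_n)$, where $2\le v_n<v_*$, $\rho_n\to0$, and $B(v_n,\rho_n)-b_n$ is bounded. A subsequence converges on $\{v\le0,\ r>0\}$ in the following sense.*

1. *$B,\lambda,D^jB,D^j\omega$ converge locally uniformly.*
2. *On every cone, $k$ converges almost everywhere and $y$ converges weakly in $L^2_{\rm loc}$.*

*The limit has $\lambda\ge0$ and obeys (5.1) and the bounds for $\lambda,D^jB,D^j\omega$ in (5.2). It solves (2.3)–(2.7) with $\gamma=\lim e^{-6b_n}$, and*
$$\partial_r\log k=2y^2/r+\nu\tag{5.4}$$
*for a nonnegative measure $\nu$ on each cone.*

*If $b_n=0$, then (2.9) and the second equation of (2.8) also hold. In this case the defect measure of $(\partial_u\psi)^2du$ is independent of $v$, and is locally comparable to $r^2|\partial_ur|\,\nu$.*

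The measure $\nu$ is the outgoing null dust of [LR].

*Proof.* The bounds just listed are invariant under rescaling. By (5.1), $\rho_ne^{2b_n}\to0$, so the domains exhaust $\{v\le0\}$.

On $v=0$, (5.1) gives $|B|\lesssim1+|\log r|^{1/2}$. Given $V$, follow backwards an outgoing ray from a sufficiently large radius. Then (5.2) bounds $B$ at one point of each cone $v\in[-V,0]$. By (5.1), $B$ is locally bounded.

Hence $\partial_r\lambda$ is locally bounded, and the flow of $D$ is locally uniformly bi-Lipschitz. Each quantity in (1) has a locally bounded $D$-derivative, and a $\partial_r$-derivative locally bounded in $L^2$ on cones. The Arzelà–Ascoli theorem gives (1).

The function $k$ is monotone in $r$ and $Dk$ is locally bounded, so Helly's theorem applies. The equations that we retain are affine in $y$, and so pass to the limit. Finally, $\partial_v\partial_u\psi=(\partial_ur)P\psi$, and the right side converges boundedly almost everywhere. The defect is therefore independent of $v$. ∎

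We will use two more facts, for the solution and for limits with $b_n=0$ and bounded $B$. Where $f\ge\frac12$,
$$d\mu\ge\tfrac12r^2\,d\log k+2rW\,dr\quad\text{on cones}.\tag{5.5}$$
Thus smallness of $\mathfrak m$ on a dyadic interval makes $B$, $\int y^2dr/r$ and the variation of $\log k$ small there. If $\mathfrak m\le\varepsilon\le\frac12$ on $[r,r_1]$, then (2.5) and (5.5) give
$$r|\omega|\lesssim\varepsilon^{1/2}+r/r_1 .\tag{5.6}$$

## 6. Exclusion of self-similar limits

**Proposition 6.1.** *For every $\varepsilon>0$ there is $\eta>0$ such that, on any cone with $2\le v<v_*$,*
$$r\le\eta^2\quad\text{and}\quad\int_{\eta r}^{r/\eta}y^2\frac{ds}s\le\eta\qquad\Longrightarrow\qquad|B(v,r)|\le\varepsilon .$$

*Proof.* *Step 1: The limit.* Otherwise, rescale about counterexamples with $\eta\to0$ and $b_n=B(v_n,r_n)$. We get a limit with $\gamma\in[0,\infty)\setminus\{1\}$, which has $B=0$ and $k$ constant on $v=0$.

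Scale $v$ so that $k=\frac12$ there, and put $u=-r$ on $v=0$. Equations (2.3) and (2.4), together with (5.2) as $r\to0$, give
$$\lambda=\tfrac14S_\gamma(0),\qquad rDB=-\tfrac14S_\gamma'(0)\qquad\text{on }v=0.\tag{6.1}$$
By (2.7), $y$ is continuous everywhere.

*Step 2: An explicit solution with the same data.* Put
$$z=\varrho^2-\gamma/4,\qquad Q=z^2+(1-\gamma)(z+\gamma/2).$$
The metric
$$h=\frac zQ\,d\varrho^2+\frac Qz(d\vartheta+\sqrt\gamma\cos\theta\,d\varphi)^2+z\,(d\theta^2+\sin^2\theta\,d\varphi^2)$$
is the Taub–NUT–AdS metric with zero mass parameter. It satisfies $\mathrm{Ric}(h)=-3h$; see [CEJM]. Hence $-dt^2+t^2h$ is a vacuum metric.

Let $ds=(z/Q)^{1/2}d\varrho$, normalized by $s=\log\varrho+O(\varrho^{-2})$. Set $u=-2te^s$ and $v=-\frac12te^{-s}$. The vacuum metric takes the form (2.1), with
$$\Omega=1,\qquad r^6=64\,t^6zQ,\qquad e^{6B}=z^2/Q .$$
Since $z$ and $Q$ are even in $\varrho$, the functions $r/|u|$ and $B$ are analytic in $v/u=\frac14e^{-2s}$ near $0$. They equal $1$ and $0$ at $v=0$. Homogeneity gives (6.1), as well as $\omega=0$ and $D\Theta=O(|u|^{-1/2})$ for small $v/u$.

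*Step 3: Uniqueness.* Put
$$U=(r/|u|,\ \partial_ur,\ B,\ k,\ \lambda,\ y,\ rDB),\qquad V=(|u|\omega,\ |u|^{1/2}D\Theta).$$
For small $v/u$, both solutions have $V$ bounded and $U$ close to the same constant. Their equations take the form $\partial_vU=|u|^{-1}F(U,V)$, with $F$ smooth. Since $\omega$ and $D\Theta$ vanish at $u=-\infty$, we also have
$$\omega=\int_{-\infty}^u|u'|^{-2}F_1(U)\,du',\qquad D\Theta=\int_{-\infty}^u|u'|^{-3/2}F_2(U,V_1)\,du' .$$
The difference of the two $V$'s is therefore bounded by the supremum, over $u'\le u$, of the difference of the two $U$'s. Grönwall's inequality in $v$ shows that the solutions agree for small $v/u$. By uniqueness for the characteristic problem, they then agree wherever $r>0$.

*Step 4: The contradiction.* Decrease $\varrho$ to the first zero of $zQ$. There $s$ has a finite limit, so on the cone $v=-1$ the function $t$ has a positive limit and $r\to0$. There are three cases.

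- If $\gamma>1$, then $Q$ has a simple zero with $z>0$, and $B=-\log r+O(1)$.
- If $0<\gamma<1$, then $z\to0$ with $Q$ bounded below, and $B=2\log r+O(1)$.
- If $\gamma=0$, then $Q\sim z$, and $B=\frac12\log r+O(1)$.

Each case contradicts (5.1). ∎

**Corollary 6.2.** *The function $B$ is bounded. For all $\varepsilon,\theta>0$ there is $r_1>0$ such that $\mathfrak m<\varepsilon$ whenever $\theta(v_*-v)\le r\le r_1$.*

*Proof.* By (5.1), Chebyshev's inequality and Proposition 6.1, the set $\{|B|>\varepsilon\}$ has $dr/r$-measure at most $C_\varepsilon$ on every cone. With (5.1), this bounds $B$. Since
$$\mathfrak m\le2r^{-2}\int_0^r(y^2+W)s\,ds,$$
the sets $\{\mathfrak m>\varepsilon\}$ also have $dr/r$-measure bounded independently of the cone.

Suppose that $\mathfrak m(v_n,r_n)\ge\varepsilon$ with $\theta(v_*-v_n)\le r_n\to0$. The mass $\mu$ increases along $D$ and along $\partial_r$, and $\lambda\lesssim1$. So on every later cone, $\mathfrak m\ge c(\varepsilon,\theta)$ on an interval $[Cr_n,2Cr_n]$, where $C=C(\theta)$. A cone close enough to $v_*$ contains arbitrarily many disjoint such intervals, which is impossible. ∎

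From now on $E\approx1$, and we rescale with $b=0$.

## 7. An estimate for regions of small mass

Let $m\in\{1,2\}$. A *weight* is a positive function $w(r)$ with
$$(r'/r)^{-5/4}\le w(r')/w(r)\le(r'/r)^{m-3/4}\qquad(r\le r').$$
Put $\|B\|_w=\sup(|B|+r|DB|)/w$.

The next proposition applies in two settings. The first is a limit from Proposition 5.2. The second is the development of any element of $\mathcal X$, restricted to $\{1\le v\le v'\}$ with $v'<v_*$. In the second setting we require that $w\ge1$ for $r\ge\frac14$, and that $|B|+r|DB|\le Kw$ for $v\le2$.

**Proposition 7.1.** *For every $K$ there are $\varepsilon_0$ and $C$ with the following property. Suppose that $K^{-1}\le k\le K$, $|B|+r|DB|\le K$ and $\|B\|_w<\infty$. Suppose that $\chi=\chi^\flat+\chi^\sharp(v)$, where*
$$|D^m\chi^\flat|\le K(1+\|B\|_w)\,r^{1/2-m}w(r),\qquad|\chi^\sharp(v+h)-\chi^\sharp(v)|\le Kh^{1/2}w(h).\tag{7.1}$$
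*If $0\le\mathfrak m\le\varepsilon_0$ and $r|\omega|\le\varepsilon_0$ wherever $w\le1$, then $\|B\|_w\le C$.*

*Proof.* *Step 1: Reduction to a linear problem.* Otherwise, take a sequence with $\varepsilon_0\to0$ and $\|B\|_w=A_n\to\infty$. Choose points $(v_n,r_n)$ at which half the supremum is attained. Then $w_n(r_n)\le2K/A_n\to0$. After rescaling about these points, the regions $\{w_n\le1\}$ exhaust $\{v\le0,\ r>0\}$.

By (5.5) and (2.7), $k$ converges locally uniformly to a constant along a subsequence. We normalize this constant to $1$. Then $\lambda\to\frac12$ and $P\to35/(8r^2)$.

Divide $\psi$ and $\chi$ by $A_nw_n(r_n)$. The increments of $\chi^\sharp$ now tend to zero. By (7.1) and $\partial_r\chi=P\psi$, a subsequence of $\chi$ converges locally uniformly. So does $\psi$, because it is the integral of $\chi$ along outgoing rays and is $O(r^{1/4})$ near $r=0$.

The limit is not identically zero. With $r=\frac12(v-u)$, it satisfies
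$$\partial_u\partial_v\psi+\frac{35}{16r^2}\psi=0,\qquad|\psi|+r|\chi|\lesssim r^{1/4}+r^{m+3/4}.$$
By (7.1) and interpolation, $|\partial_v^i\chi|\lesssim r^{m-1/4-i}$ for $r\ge1$ and $0\le i\le m$.

*Step 2: The limit vanishes.* The equation says that $r^{-7/2}\psi$ is a radial wave on $\mathbb R^{1+8}$. Let $F$ be a radial test function supported in $\{v<0\}$. Let $\zeta$ solve $\Box\zeta=F$ and vanish in the future, and put $Z=r^{7/2}\zeta$.

On $\{u=-\tau\}$ with $\tau$ large, the standard decay of free waves gives
$$|\partial_u^iZ|\lesssim\tau^{-i}\langle v\rangle^{-7/2}\quad(|v|\le\tau/2),\qquad|T^mZ|\lesssim r^{7/2}\tau^{-7-m}\quad(|v|\ge\tau/4).$$
Green's identity on $\{u\ge-\tau\}$ has no contribution from the axis. It yields
$$\int_{\mathbb R^{1+8}}(T^mF)\,r^{-7/2}\psi=c\int_{-\tau}^0(T^mZ)\,\chi(-\tau,v)\,dv .$$

Split the right side with a smooth cutoff in $v/\tau$. The part with $|v|\ge\tau/4$ is $O(\tau^{-11/4})$. In the other part, expand $T^m=(\partial_u+\partial_v)^m$ and integrate the $v$-derivatives by parts. Every term is $O(\tau^{-1/4})$. Hence $T^m\psi=0$.

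Since $\psi$ is bounded in $v$ at fixed $r$, it is static. So $\psi=c_1r^{7/2}+c_2r^{-5/2}$, and the bounds force $\psi=0$. This is a contradiction. ∎

To verify (7.1) we will use
$$\partial_rD^j\chi=(D+\partial_r\lambda)^j(P\psi).\tag{7.2}$$
The derivative $\partial_r\psi$ is controlled separately. Equations (2.6), (2.7) and (2.9) give
$$D(f\partial_r\psi)=fP\psi-\frac{4r(DB)^2}{kf}\,f\partial_r\psi .$$
The last term has a favourable sign, and $f\,dv=2\,dr/k$ along outgoing rays. For an untrapped smooth solution with $k\approx 1$ and bounded $B$, integration from the axis therefore gives
$$f|y|\lesssim(1+\|B\|_w)\,w,\tag{7.3}$$
provided $r^{1/4}w$ is nondecreasing and $w\gtrsim r$.

## 8. Exclusion of concentration and the proof of Theorem 4.2

**Proposition 8.1.** *For every $\varepsilon>0$ there is $r_1>0$ such that $\mathfrak m<\varepsilon$ for all $r\le r_1$ and all $v<v_*$.*

*Proof.* We may assume that $\varepsilon$ is small. Take $r_1$ from Corollary 6.2 with $\theta=1$, and define
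$$\rho(v)=\sup\{r\le r_1:\mathfrak m(v,r)\ge\varepsilon\},$$
with $\sup\emptyset=0$. By that corollary, $\rho(v)=o(v_*-v)$. If $\rho$ vanishes near $v_*$, we are done after decreasing $r_1$. Suppose it does not.

*Step 1: An ancient limit.* Given $n$, start at a point $v=v_*-d$ with $\rho(v)>0$, where $d$ is so small that $\rho\le d/(4n)$ on $[v_*-2d,v_*)$. Whenever $\rho$ exceeds $2\rho(v)$ somewhere in $[v-n\rho(v),v]$, move to such a point.

The total displacement is at most $d/2$, so the process stops, at a point $v_n$. Rescaling by $\rho(v_n)$ produces a limit on $\{v\le0\}$ with
$$\mathfrak m\le\varepsilon\quad(r>2),\qquad\mu(0,r)\ge\varepsilon\quad(r>1).$$

*Step 2: An eternal limit of constant mass.* Apply Proposition 7.1 with $m=1$, $\chi^\sharp=0$ and $w=(2/r)^{5/4}+\sigma$. Condition (7.1) follows by integrating (7.2) from $r=\infty$, where $D\chi$ vanishes by (5.2). The smallness of $\omega$ is (5.6). Letting $\sigma\to0$, we obtain
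$$|B|+r|DB|\lesssim r^{-5/4},\qquad 0\le D\mu\lesssim r^{-3/2}\qquad(r>2).\tag{8.1}$$

In this region $\lambda\approx1$. Integrating $D\mu$ outwards from $r=3$ shows that $\mu(0,r)$ is bounded. It therefore increases to a limit $M_\infty\ge\varepsilon$. The outgoing ray from $(v,r)$ meets $v=0$ at a radius that tends to infinity as $v\to-\infty$.

Translate towards $v=-\infty$ and pass to a further limit. By a diagonal argument, this is again a limit of rescalings of the original solution. It is defined for all $v\in\mathbb R$, obeys (8.1), and satisfies
$$|\mu-M_\infty|\lesssim r^{-1/2}\qquad(r>2).\tag{8.2}$$

*Step 3: There is no dust and no outgoing radiation.* Since $\partial_r\lambda=O(r^{-3})$, the quantity $\partial_ur$ changes only by a bounded factor along outgoing rays in $\{r>2\}$. Consider a tube of such rays.

By (8.2) and (5.5), both $\int r^2d\nu$ and $\int(\partial_r\psi)^2dr$ over its cross-section tend to zero as $v\to\infty$. The dust is transported, so $\nu=0$. Moreover $\partial_v\partial_u\psi=O(r^{-7/4})$, so $\partial_u\psi$ has a limit at $v=\infty$, and this limit must vanish. Hence $\partial_r\psi$ is obtained by integrating (2.9) from infinity, and $|\partial_r\psi|\lesssim r^{-3/4}$.

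We claim that $|\partial_r^{i+1}\psi|\lesssim_i r^{1/2-i}$ for all $i$. Suppose this holds for indices below $i\ge1$. By (2.2) and (2.3), we have
$$|\partial_r^lB|+|\partial_r^lk|+r|\partial_r^{l+1}\lambda|\lesssim r^{-l}\qquad(l\le i).$$
Differentiating (2.9) gives
$$\bigl(D+(i+1)\partial_r\lambda\bigr)\partial_r^{i+1}\psi=O(r^{-1/2-i}).$$
The right side is integrable, so the integral formula for $\partial_r\psi$ may be differentiated. This proves the claim.

Together with the $D$-derivative bounds of Proposition 5.1 and the commutation formula, the claim controls all mixed derivatives, with a gain of $r^{-1}$ for each derivative. In particular $|Tk|\lesssim r^{-1}$, so $\lim_{r\to\infty}k$ is constant. Normalize it to $1$. Then
$$U=(B,\ r^{-1/2}\partial_r\psi,\ \log k,\ \mathfrak m)$$
tends to zero uniformly as $r\to\infty$, and
$$A_j(r):=\sup_v|T^jU|\lesssim_jr^{-j}.$$

*Step 4: The limit is static near infinity.* Equations (2.2), (2.8) and (2.9) form a system
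$$r\partial_rU+r\,c(U)\,TU=F(U),\qquad c=\mathrm{diag}(0,\lambda^{-1},0,0),\tag{8.3}$$
where $F$ is smooth and $F(0)=0$. Apply $T^j$. By the Landau–Kolmogorov interpolation inequalities on $\mathbb R$, all terms other than the transport terms and $F'(0)T^jU$ are bounded by
$$C_j(A_0+rA_1)A_j .$$
Here $A_0\to0$, and $rA_1\lesssim(A_0\,r^2A_2)^{1/2}\to0$. Integrate each component from infinity along its characteristics. For $r\ge R_j$ we get
$$A_j(r)\le C_0\int_r^\infty A_j(s)\frac{ds}s,$$
with $C_0$ independent of $j$. Choose $j>C_0$. Since $A_j\lesssim r^{-j}$, it follows that $A_j=0$ for $r\ge R_j$. Thus $U$ is a bounded polynomial in $v$, and is independent of $v$.

*Step 5: The contradiction.* Let $(r_h,\infty)$ be the largest interval on which the limit is static and vacuum with $\lambda>0$.

Suppose that $r_h>0$ and $\lambda(r_h)>0$. Then $\lambda$ is bounded below on a strip around $r=r_h$, so all outgoing rays in the strip enter the static region. In the strip, therefore, $\nu=0$, $U$ is bounded, and (8.3) holds. Let $U_s(r)$ continue the static solution as a solution of the ordinary differential equation. Since $TU_s=0$, Grönwall's inequality along the characteristics of (8.3) gives $U=U_s$ slightly below $r_h$. This contradicts maximality.

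So either $r_h=0$ or $\lambda(r_h)=0$. On $(r_h,\infty)$ we have $DB=\lambda\partial_rB$, and (2.4) becomes $\partial_r(r^3\lambda\partial_rB)=\frac14krW'$. Multiplying by $B$ gives
$$\int_{r_h}^\infty\left(r^3\lambda(\partial_rB)^2+\tfrac14krBW'\right)dr=\Big[r^3B\,DB\Big]_{r_h}^\infty .$$

The boundary term vanishes at infinity by (8.1), and at $r_h=0$ by (5.2). If $r_h>0$, then $\lambda\lesssim r-r_h$. Since $DB$ is continuous and $DB/\lambda$ is square integrable, $DB(r_h)=0$. In all cases, $B=0$ on $(r_h,\infty)$.

Hence $f=1-M_\infty/r^2$ there, and $r_h^2=M_\infty>0$. By continuity, $S(B)>0$ near $r_h$. Now (2.3) gives $\lambda<0$ just below $r_h$, contradicting $\lambda\ge0$. ∎

*Proof of Theorem 4.2.* By Proposition 8.1 and (5.6), $\mathfrak m+r|\omega|$ is as small as we wish for $r\le r_2$, once $r_2$ is small. Apply Proposition 7.1 on $\{v\le v'\}$ with $m=2$, $\chi^\sharp=0$ and $w=r/r_2$.

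To check (7.1), first integrate (7.2) with $j=1$ from the axis. This gives $|D\chi|\lesssim\|B\|_wr^{-1/2}w$. Then integrate (7.2) with $j=2$ inwards from the data. The constant $K$ obtained in this way is independent of $v'$ and $r_2$.

Proposition 7.1 and (7.3) now give
$$|B|/r+|DB|+|\partial_rB|\lesssim1$$
near the axis, uniformly for $v<v_*$. By Proposition A.1, the axis extends beyond $v_*$. This is a contradiction. ∎

## 9. Formation of trapped surfaces

*Proof of Theorem 4.3.* The perturbation tends to zero in $H^1$ as $\delta\to0$, so the new function belongs to $\mathcal X$ for small $\delta$.

*Step 1: Setup.* Write $\kappa=\kappa(v_0)$ and replace $v$ by $\kappa(v-v_0)$. Then $k=1$ at the vertex of the cone $v=0$, and the pulse occupies $0\le v\le\ell:=\kappa\delta$. Put $\rho=A\ell$, and define $u_1$ by $r(u_1,0)=\rho$. We work in $[0,u_1]\times[0,\ell]$.

A bar denotes the value on $v=0$, viewed as a function of $r$ and extended smoothly to slightly larger $r$. Thus
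$$\bar k=1+O(r),\quad\bar B=O(r^2),\quad\bar\Theta=O(r^{5/2}),\quad\bar\mu=O(r^6),$$
with the corresponding bounds for derivatives, and $0<\bar f\le1$.

Constants $C_*$ may depend on everything except $\delta$, while $C$ depends only on $G$. **In this proof, $X\lesssim Y$ means $X\le C(1+C_*r)Y$.** On $u=0$ we have
$$\Theta=\bar\Theta+A\ell^{1/2}G'(v/\ell)+O(C_*\ell),\qquad |k-\bar k|\le C_*\ell .$$
With $C_1=C_1(G)$ to be chosen, make the bootstrap assumptions
$$|\Theta-\bar\Theta-A\ell^{1/2}G'|\le\tfrac1{10}A\ell^{1/2},\quad|\log(k/\bar k)|\le\tfrac1{10},\quad|B-\bar B|\le1,\quad|f|\le C_1 .$$

*Step 2: Outgoing integrations.* Along an outgoing segment, $r$ changes by a relative amount at most $C/A+C_*\ell$. In particular $r\ge\rho/2$. Integrating $DB=r^{-3/2}\Theta$, and then (2.7), gives
$$|B-\bar B|+r|\partial_rB-\partial_r\bar B|\lesssim A\ell^{3/2}r^{-3/2}+C_*\ell r .\tag{9.1}$$
Integrating (2.8) then gives
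$$|f-\bar f|\le C_2\rho^2/r^2+C_*\ell .\tag{9.2}$$
The term $2r\lambda W$ contributes only $O(A^{-2})\rho^2/r^2+O(C_*\ell)$ to this bound. So, for large $A$, the constant $C_2$ is independent of $C_1$. Choosing $C_1=4C_2+2$, we improve the last two assumptions.

*Step 3: Ingoing integrations.* By (2.2) and (9.1),
$$|\log(k/\bar k)|\le CA^2\ell^3r^{-3}+C_*\ell\le C/A+C_*\ell .$$
Subtract the barred version of (2.4), and use this estimate together with (9.1) and (9.2). We obtain
$$|\partial_r(\Theta-\bar\Theta)|\lesssim A\ell^{3/2}r^{-2}+C_*\ell .$$
The integral over $r\ge\rho/2$ is at most $C\ell^{1/2}+C_*\ell$. Thus the first two assumptions also improve, when $A$ is large and then $\delta$ is small. By Lemma 3.2(1), the solution exists on the whole rectangle.

*Step 4: Trapping.* On $u=u_1$ we have
$$r\le\tfrac65\rho,\qquad k\le\tfrac65,\qquad\|\Theta\|_{L^2(0,\ell)}\ge\tfrac45\rho .$$
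If $\lambda\ge0$ on this whole segment, then (2.8) gives $\mu(u_1,\ell)\ge2\rho^2>r^2$. This means $\lambda(u_1,\ell)<0$, a contradiction. So the segment contains a trapped sphere. ∎

## 10. Stability at critical regularity

*Proof of Theorem 4.4.* Bars now refer to the development of $\bar B_0$. We compare the solutions as functions of $(v,r)$, and often omit $n$. On $\{v\le v'\}$, with $v'\le v_0$, make the bootstrap assumption
$$|\log(k/\bar k)|+|f-\bar f|+|B-\bar B|\le\varepsilon .\tag{10.1}$$
For small $\varepsilon$ this gives $k\approx f\approx1$. The data converge in $C^1$, so the proof of Proposition 5.1 yields $|DB|+|\omega|\lesssim r^{-1}$, uniformly in $n$.

*Step 1: A bound near the axis.* Let $\chi_n^\sharp(v)$ be the value of $\chi$ on $u=0$. These functions converge in $H^1([1,v_0])$ to a smooth function $\bar\chi^\sharp$. Extend the difference to $\mathbb R$ with comparable norm. With Littlewood–Paley projections $P_j$, $j\ge0$, set
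$$d_j=2^{j/2}\|P_j(\chi_n^\sharp-\bar\chi^\sharp)\|_\infty,\qquad w(r)=r^{1/4}+\sum_jd_j\min\{(2^jr)^{1/4},(2^jr)^{-1/4}\}.$$
Bernstein's inequality gives $\sum d_j^2\to0$. Hence
$$w(r)^2+q(r)\lesssim r^{1/2}+o(1),\qquad q(r):=\int_0^rw^2\frac{ds}s .\tag{10.2}$$

The second condition in (7.1) holds by construction. The first holds with $m=1$, by integrating (7.2) from $u=0$. By (10.1) and (5.6), $\mathfrak m+r|\omega|$ is small near the axis. So Proposition 7.1 applies to a fixed multiple of $w$. With (7.3), it gives
$$|B|+r|DB|+|y|\lesssim w .$$
Equations (2.8), (2.5), (2.3) and (2.6) then give
$$\mathfrak m+r|\omega|+r|\partial_r\lambda|+r|T\lambda|\lesssim w^2 .\tag{10.3}$$

*Step 2: An energy estimate for the difference.* Put
$$\phi=\psi-\bar\psi,\quad\eta=\partial_r\phi,\quad\xi=D\phi,\quad P_0=\frac{35\lambda}{4r^2},\quad\mathbf E(v)=\int\left(\eta^2+\frac{\phi^2}{r^2}\right)dr .$$
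By (2.9),
$$\partial_r\xi=T\eta+\partial_r(\lambda\eta)=P_0\phi+F,$$
where
$$F=(P-P_0)\phi+(P-\bar P)\bar\psi-\partial_r\bigl((\lambda-\bar\lambda)\partial_r\bar\psi\bigr).$$
Cauchy–Schwarz in (2.2) and (2.3) gives
$$|B-\bar B|+|k-\bar k|+|\lambda-\bar\lambda|\lesssim\mathbf E^{1/2}/r+o(1).\tag{10.4}$$
Since $\bar\psi=O(r^{7/2})$, it follows that
$$|F|\lesssim w|\phi|/r^2+\mathbf E^{1/2}+o(1).$$

Let $\alpha=e^{-Lq}$ and $\beta=2e^{Lq}$. Multiplying by $2(\alpha\lambda\eta-\beta\xi)$, we obtain
$$\begin{aligned}&T(\alpha\lambda\eta^2+\beta P_0\phi^2)+\partial_r\bigl(\alpha\lambda^2\eta^2-\beta\xi^2+(\beta-\alpha)\lambda P_0\phi^2\bigr)\\&\qquad+\frac{Lw^2}r(\alpha\lambda^2\eta^2+\beta\xi^2)-\partial_r\bigl((\beta-\alpha)\lambda P_0\bigr)\phi^2\\&\quad=\alpha(T\lambda)\eta^2+\beta(TP_0)\phi^2+2(\alpha\lambda\eta-\beta\xi)F .\end{aligned}$$

For fixed $L$, small $r$ and large $n$, the last term on the left is at least $c\beta\phi^2/r^3$, by (10.2) and (10.3). Choose $L$ large. By (10.3) and Young's inequality, the second line absorbs the right side, up to terms whose integral over a cone is $O(\mathbf E)+o(1)$. These terms include all contributions of $\phi^2$ away from the axis.

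There is no flux through the axis. On $u=0$ the $\eta^2$ terms cancel, and the remaining flux is $o(1)$. Since $\mathbf E(2)=0$, Grönwall's inequality gives $\sup_v\mathbf E\to0$.

*Step 3: Conclusion.* By (10.4), $(B,k,f)$ converge uniformly away from the axis. On $r\le r_3$, the quantities $B$ and $\mathfrak m$, and the variation of $\log k$, are $O(r_3^{1/4})+o(1)$ by Step 1. The convergence is therefore uniform everywhere, and (10.1) improves. By Theorem 4.2, the solutions extend past $v_0$.

Integrating (2.4) and (2.9) from the axis shows that $DB$ and $\partial_rB$ also converge, uniformly on compact subsets of $\{v=v_0,\ r>0\}$. So the characteristic data for the rectangle with future corner $(u_1,v_1)$ converge in $C^1$, when the ingoing side is parametrized by $r$. This rectangle is away from the axis. By continuous dependence for the semilinear system, $\lambda<0$ at its corner for large $n$. ∎

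## Appendix A. Persistence of regularity

**Proposition A.1.** *Let $v_1<\infty$, with $v_1\le v_*$. Suppose that on $\{v<v_1\}$ we have $\lambda>0$ and $k\approx1$, and that $|B|/r+|DB|+|\partial_rB|\lesssim1$ near the axis. Then $v_*>v_1$.*

*Proof.* *Step 1: Polar coordinates.* Near the axis $f\approx1$. Write the quotient metric as $-fN^2dt^2+f^{-1}dr^2$, with $N=1$ on the axis. In this proof $\partial_r$ is taken at fixed $t$. Put
$$c=fN,\qquad\Pi=\partial_tB/c,\qquad e=\Pi^2+(\partial_rB)^2\lesssim1 .$$
The constraint equations give
$$\partial_r\log N=2re,\quad\partial_r(N\mu)=2r^3N\left(e+\frac W{r^2}\right),\quad\partial_rc=2rN\left(\frac\mu{r^4}-\frac W{r^2}\right).\tag{A.1}$$
Regard $\phi=B/r^2$ and $p=\Pi/r^2$ as radial functions of $X\in\mathbb R^8$. With $W'(B)=2B(8+BH(B))$, the wave equation becomes
$$\partial_t\phi=cp,\qquad\partial_tp=\operatorname{div}(c\nabla\phi)+V\phi-NH(B)\phi^2,\qquad V=\frac{2\partial_rc}r-\frac{8N\mu}{r^4}.\tag{A.2}$$

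The slice $t=\mathrm{const}$ meets $\{v\le v_1\}$ in a ball of radius $\tau(t)$, with $\tau'=-c\approx-1$. By Lemma 3.2(2), the solution is smooth on a neighbourhood of this closed ball.

*Step 2: A tame estimate.* Rescale the ball to unit size. Then
$$|X|^2(|p|+|\nabla\phi|)+|X||\phi|\lesssim\tau .$$
Fix $l\ge4$ and put $\mathcal N=\tau+\|\phi\|_{H^{l+1}}+\|p\|_{H^l}$. Call a tensor field $F$ *tame* if
$$|F|\lesssim\tau,\qquad\||X|^{-2}\nabla^{\le l}F\|_{L^2}\lesssim\mathcal N .$$

Let $\mathcal M$ be the maximal operator on the ball. We use the pointwise inequality [Kal, MS]
$$|\nabla^jF|\lesssim(\mathcal MF)^{1-j/l}(\mathcal M\nabla^{\le l}F)^{j/l}.$$
We also use that, for $0\le\sigma\le2$, one has $\mathcal M(|X|^{-\sigma})\lesssim|X|^{-\sigma}$, and $\mathcal M$ is bounded on $L^2(|X|^{-2\sigma}dX)$ [Ste, Ch. V].

It follows that products of tame fields are tame, as are smooth functions of them that vanish at zero. It also follows that
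$$\||\nabla^iF|\,|\nabla^jY|\|_{L^2}\lesssim\tau\mathcal N\qquad(i+j\le l)\tag{A.3}$$
whenever $F$ is tame, $|Y|\lesssim\tau|X|^{-2}$ and $\|Y\|_{H^l}\lesssim\mathcal N$. Similarly,
$$\|\phi^2\|_{H^l}\lesssim\tau\||X|^{-1}\nabla^{\le l}\phi\|_{L^2}\lesssim\tau\mathcal N .$$

By Hardy's inequality, $|X|^2p$, $|X|^2\nabla\phi$ and $X\phi$ are tame. Hence so are $B$, $e$ and $W/r^2$, and so is $N-1$ by (A.1). Next,
$$\frac{N\mu}{r^4}(X)=2\int_0^1\sigma^3\bigl[N(e+W/r^2)\bigr](\sigma X)\,d\sigma$$
is tame, because dilation by $\sigma$ increases the weighted norm by at most $\sigma^{-2}$. Thus $\nabla c$, $V$ and $N H(B)-H(0)$ are tame.

Commute (A.2) with $\nabla^l$. The error terms in the energy identity are $\nabla^{i+1}c\,\nabla^j(p,\nabla\phi)$ with $i+j=l$, and $\nabla^l(V\phi-NH\phi^2)$. By (A.3), they are $O(\tau\mathcal N)$ in $L^2$.

*Step 3: Extension.* In the original scale, let $\mathbf E_l=\|\nabla^l(p,\nabla\phi)\|_{L^2(|X|\le\tau)}$. Interpolation gives $\mathcal N\lesssim\tau+\tau^{l-1}\mathbf E_l$. The flux through the null boundary has a favourable sign, so Step 2 yields
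$$\frac d{dt}\mathbf E_l\lesssim\mathbf E_l+\tau^{2-l}.$$
Hence $\mathbf E_l\lesssim\tau^{3-l}$, and $\mathcal N\to0$ as $\tau\to0$, for every $l$.

Fix $l$ large and $\tau$ small. The rescaled data are then small in $H^{l+1}\times H^l$ on a ball of radius slightly larger than $1$. Extend $(\phi,p)$ to small smooth compactly supported radial functions, and solve (A.1). This gives vacuum data on $\mathbb R^4$ close to the trivial data.

By Cauchy stability, the development of the slightly larger ball contains a neighbourhood of the vertex of the cone $v=v_1$. Therefore $v_*>v_1$. ∎

## References

[AS] S. Alexakis and V. Schlue. Non-existence of time-periodic vacuum space-times. *J. Differential Geom.* 108, 2018.

[Ali] S. Alinhac. The null condition for quasilinear wave equations in two space dimensions I. *Invent. Math.* 145, 2001.

[An] X. An. Naked singularity censoring with anisotropic apparent horizon. *Ann. of Math.* 201, 2025.

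[AT] X. An and H. K. Tan. A proof of weak cosmic censorship conjecture for the spherically symmetric Einstein–Maxwell–charged scalar field system. arXiv:2402.16250.

[BCS] P. Bizoń, T. Chmaj and B. G. Schmidt. Critical behavior in vacuum gravitational collapse in 4+1 dimensions. *Phys. Rev. Lett.* 95, 2005.

[CEJM] A. Chamblin, R. Emparan, C. V. Johnson and R. C. Myers. Large N phases, gravitational instantons and the nuts and bolts of AdS holography. *Phys. Rev. D* 59, 1999.

[C87] D. Christodoulou. A mathematical theory of gravitational collapse. *Comm. Math. Phys.* 109, 1987.

[C93] D. Christodoulou. Bounded variation solutions of the spherically symmetric Einstein-scalar field equations. *Comm. Pure Appl. Math.* 46, 1993.

[C94] D. Christodoulou. Examples of naked singularity formation in the gravitational collapse of a scalar field. *Ann. of Math.* 140, 1994.

[C99a] D. Christodoulou. The instability of naked singularities in the gravitational collapse of a scalar field. *Ann. of Math.* 149, 1999.

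[C99b] D. Christodoulou. On the global initial value problem and the issue of singularities. *Classical Quantum Gravity* 16, 1999.

[C09] D. Christodoulou. *The formation of black holes in general relativity.* EMS, 2009.

[Cic] S. Cicortas. Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in 2+1 dimensions. arXiv:2605.19143.

[Daf] M. Dafermos. Spherically symmetric spacetimes with a trapped surface. *Classical Quantum Gravity* 22, 2005.

[DH] M. Dafermos and G. Holzegel. On the nonlinear stability of higher-dimensional triaxial Bianchi IX black holes. *Adv. Theor. Math. Phys.* 10, 2006.

[DKM] T. Duyckaerts, C. Kenig and F. Merle. Scattering for radial, bounded solutions of focusing supercritical wave equations. *Int. Math. Res. Not.*, 2014.

[FG] C. Fefferman and C. R. Graham. *The ambient metric.* Princeton University Press, 2012.

[Hol] G. Holzegel. Stability and decay-rates for the five-dimensional Schwarzschild metric under biaxial perturbations. *Adv. Theor. Math. Phys.* 14, 2010.

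[Kal] A. Kałamajska. Pointwise multiplicative inequalities and Nirenberg type estimates in weighted Sobolev spaces. *Studia Math.* 108, 1994.

[Li] J. Li. Interior instability of naked singularities of a scalar field. Preprint, 2025.

[LL] J. Li and J. Liu. Instability of spherical naked singularities of a scalar field under gravitational perturbations. arXiv:1710.02422.

[LR] J. Luk and I. Rodnianski. High-frequency limits and null dust shell solutions in general relativity. arXiv:2009.08968.

[MS] V. Maz'ya and T. Shaposhnikova. On pointwise interpolation inequalities for derivatives. *Math. Bohem.* 124, 1999.

[Ped] H. Pedersen. Einstein metrics, spinning top motions and monopoles. *Math. Ann.* 274, 1986.

[Pen] R. Penrose. Gravitational collapse: the role of general relativity. *Riv. Nuovo Cimento* 1, 1969.

[PQS] P. Poláčik, P. Quittner and P. Souplet. Singularity and decay estimates in superlinear problems via Liouville-type theorems I. *Duke Math. J.* 139, 2007.

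[RS] I. Rodnianski and Y. Shlapentokh-Rothman. Naked singularities for the Einstein vacuum equations: the exterior solution. *Ann. of Math.* 198, 2023.

[Sim] L. Simon. Schauder estimates by scaling. *Calc. Var. Partial Differential Equations* 5, 1997.

[Ste] E. M. Stein. *Harmonic analysis.* Princeton University Press, 1993.
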